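\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[OT2,T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\fH}{\mathfrak H}
\newcommand{\cT}{\mathcal T}
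\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\rH}{\mathrm H}
\newcommand{\sfM}{\mathsf M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\rec}{rec}

\begin{document}

\title[Heegner symbols and Selmer groups]{Heegner symbols and the Tate--Shafarevich group of a product of two elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
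Let $E_1$ and $E_2$ be elliptic curves over $\Q$ without complex multiplication that are not geometrically isogenous. We prove that one integer, independent of $n$, annihilates every extension of $E_1[n]$ by $E_2[n]$ that is finite flat at the good primes and split at the bad ones. Under a local condition, which holds for instance when the conductors are coprime, it follows that the Bloch--Kato Selmer group of $h^1(E_1)\otimes h^1(E_2)(1)$ with divisible coefficients is zero for all but finitely many primes, so that the full Tate--Shafarevich group of this motive is finite. This is the counterpart for two different curves of Flach's theorem on the symmetric square. The proof applies Kolyvagin's derivative to exterior products of Heegner points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E_1$ and $E_2$ be elliptic curves over $\Q$. Bloch and Kato \cite{BK90} attach Tate--Shafarevich groups to the Tate twists of the motive $h^1(E_1)\otimes h^1(E_2)$ and conjecture that they are finite. At the two integers next to the center of the functional equation, the case $E_1=E_2$ was settled by Flach \cite{Fla92}. We settle the case of two non-isogenous curves without complex multiplication, under a condition at their common bad primes.

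What has to be proved is that a Selmer group with torsion coefficients vanishes for almost every prime. We obtain this from a bound that is uniform in all primes at once. It comes from zero-cycles on $E_1\times E_2$ supported on pairs of Heegner points, and no $p$-adic $L$-function or $p$-adic regulator is involved.

\subsection{Main results}

Let $N_i$ be the conductor of $E_i$, and $\pi_i$ the cuspidal automorphic representation of $\GL_2(\A)$ attached to it.

\begin{assumption}\label{as:main}
We consider the following conditions.
\begin{description}
\item[(E1)] $\End_{\Qb}(E_1)=\End_{\Qb}(E_2)=\Z$.
\item[(E2)] $E_1$ and $E_2$ are not isogenous over $\Qb$.
\item[(E3)] $\pi_{1,v}\not\simeq\pi_{2,v}$ for every prime $v$ dividing both $N_1$ and $N_2$.
\end{description}
\end{assumption}

Put $\sfM=h^1(E_1)\otimes h^1(E_2)$. The $p$-adic realization $V_p$ of $\sfM(1)$ contains the lattice
\[T_p=\Hom(T_pE_1,T_pE_2),\qquad\text{and}\qquad T_p(1)=T_pE_1\otimes T_pE_2.\]
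The Selmer group $\rH^1_f(\Q,V_p/T_p)$ consists of the classes that come from $\rH^1_f(\Q_v,V_p)$ at every place $v$. Its quotient by the maximal divisible subgroup is finite. The direct sum of these quotients over \emph{all} $p$ is the Tate--Shafarevich group $\Sha(\sfM(1))$. The group $\Sha(\sfM(2))$ is defined in the same way from the lattices $T_p(1)$.

\begin{theorem}\label{th:sha}
Suppose that (E1), (E2) and (E3) hold.
\begin{enumerate}
\item The group $\rH^1_f(\Q,V_p/T_p)$ is zero for all but finitely many primes $p$. It is finite for every $p\nmid 2N_1N_2$.
\item The groups $\Sha(\sfM(1))$ and $\Sha(\sfM(2))$ are finite.
\end{enumerate}
\end{theorem}

We deduce this from a statement on finite group schemes that does not need (E3). Fix a positive multiple $N$ of $N_1N_2$. For $n\geq1$, put $M_n=\Hom(E_1[n],E_2[n])$.

\begin{definition}\label{de:selmer}
Let $\Sel_N(n)\subset\rH^1(\Q,M_n)$ be the group of generic fibers of those extensions
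\begin{equation}\label{eq:W}
0\to E_2[n]\to W\to E_1[n]\to0
\end{equation}
of finite flat $\Z/n$-module schemes over $\Z[1/N]$ that split over $\Q_v$ for every $v\mid N$.
\end{definition}

\begin{theorem}\label{th:uniform}
Suppose that (E1) and (E2) hold. There is an integer $e\geq1$, depending only on $E_1$, $E_2$ and $N$, such that $e\cdot\Sel_N(n)=0$ for all $n\geq1$.
\end{theorem}

\begin{corollary}\label{co:h2}
Suppose that (E1) and (E2) hold. The localization map
\[\rH^2(\Z[1/Np],T_pE_1\otimes T_pE_2)\to\bigoplus_{v\mid Np\infty}\rH^2(\Q_v,T_pE_1\otimes T_pE_2)\]
has finite kernel for every prime $p$, and is injective for all but finitely many $p$.
\end{corollary}

\subsection{Relation with the Bloch--Kato conjecture}

The function $L(\sfM,s)$ has a functional equation under $s\mapsto3-s$ and has no critical values. Under (E2) it is finite and non-zero at $s=2$, and it has a simple zero at $s=1$. The Bloch--Kato conjecture therefore predicts
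\begin{equation}\label{eq:rank}
\rH^1_f(\Q,V_p)=0,\qquad\dim\rH^1_f(\Q,V_p(1))=1,
\end{equation}
together with the finiteness of $\Sha(\sfM(2))$ and a formula for $L(\sfM,2)$ involving its order. Theorem \ref{th:sha} gives the finiteness. It also gives \eqref{eq:rank} for $p\nmid2N_1N_2$, because the Euler characteristic formula of \cite{FPR94} shows that the two dimensions differ by $3-2=1$.

The closest earlier result for non-isogenous curves is that of Lei, Loeffler and Zerbes \cite[Theorem 7.4.2]{LLZ14}. They use the Euler system of Beilinson--Flach elements to prove that the strict Selmer group of a product of two weight two forms is finite, under technical hypotheses, provided that a value of the $p$-adic Rankin--Selberg $L$-function is non-zero. That value is outside the range of interpolation, and by \cite{BDR15} it is a $p$-adic regulator. To reach the full Tate--Shafarevich group in this way, one would have to control the regulator modulo $p$ for almost all $p$. The theorems of \cite{KLZ17} that start from a complex $L$-value need a critical value, and hence forms of different weights.

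\begin{remark}
We do not compute the order of $\Sha(\sfM(2))$, and we do not prove \eqref{eq:rank} for $p\mid2N_1N_2$. Condition (E3) is used only to compare the Bloch--Kato local conditions at the bad primes with those of Definition \ref{de:selmer}.
\end{remark}

\subsection{Comparison with Flach's work}

Flach's argument, like the work of Langer and Saito \cite{LS96} on torsion zero-cycles, uses the graph of Frobenius on the reduction of $E\times E$ modulo an auxiliary prime $\ell$. For non-isogenous curves the corresponding class is zero. We use zero-cycles on the generic fiber in its place, as indicated in Table \ref{ta:compare}.

\begin{table}[h]
\centering\small
\begin{tabular}{c||c|c}
\hline
& Flach's case & our case\\\hline
surface & $E\times E$ & $E_1\times E_2$\\\hline
cycle attached to $\ell$ & graph of Frobenius & derivative of Heegner symbols\\\hline
source of relations & modular units & Borcherds products\\\hline
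non-vanishing input & modular degree & Heegner points of infinite order\\\hline
\end{tabular}
\caption{The two arguments}\label{ta:compare}
\end{table}

Heegner points were used by Prasanna and Srinivas to produce rational equivalences on certain products of two elliptic curves; see the account in \cite{Lov20}, and see \cite{GL22} for further examples. Here we need such equivalences for infinitely many conductors, with denominators that stay bounded.

\subsection{Strategy of proof}

In \S\ref{s2} we show that Kudla's special zero-cycles \cite{Kud97} of a fixed level have bounded order in a suitable class group of $E_1\times E_2$. There are two steps. Borcherds products and a Sturm bound give finite generation. Then the generating series of the cycles is a Siegel cusp form of weight two, by the method of Zhang \cite{Zha09}, Bruinier \cite{Bru15} and Westerholt-Raum \cite{WR15}, and a sign obstruction forces this form to vanish. The obstruction is the familiar one for Yoshida lifts \cite{Rob01}. Vanishing of cycles for reasons of local signs also appears in the work of Qiu and Zhang \cite{QZ24}.

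In \S\ref{s3} we attach to an extension \eqref{eq:W} a functional on zero-cycles. It is a Cassels--Tate pairing in the spirit of \cite{Fla90,MS21}. We show that it respects the relations of \S\ref{s2}, and we evaluate it on the derivative, in the sense of Kolyvagin \cite{Kol90}, of a symbol of two Heegner points. The answer involves only the action of $\Fr_\ell$ on $W$ and the reductions modulo $\ell$ of a fixed set of points.

In \S\ref{s4} we choose these points with the theorem of Cornut and Vatsal \cite{CV07}, and we conclude by the Chebotarev density theorem.

\subsection{Notation and conventions}

Conditions (E1) and (E2) are in force from now on.
\begin{itemize}
\item We fix $\Qb\subset\C$. The absolute Galois group of a field $F$ is $G_F$, and $\Fr$ is the arithmetic Frobenius element or the Frobenius morphism.
\item We write $\fH$ for the upper half plane, $\mathbf e(z)=e^{2\pi iz}$, and $q=\mathbf e(\tau)$.
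\item We put $X=E_1\times E_2$. The letters $E_i$ and $X$ also denote the abelian schemes over $\Z[1/N]$ extending these varieties.
\item We fix non-constant morphisms $\psi_i\colon X_0(N)\to X_0(N_i)\to E_i$ over $\Q$ that send every cusp to $0$. They exist by modularity and the Manin--Drinfeld theorem. For $\ell\nmid N$, the sum of $\psi_i$ over the Hecke divisor $\mathrm T_\ell z$ is $a_\ell(E_i)\psi_i(z)$. We put $\psi=\psi_1\times\psi_2$.
\item We fix an imaginary quadratic field $K$ with $O_K^\times=\{\pm1\}$ in which all prime factors of $N$ split, and an ideal $\mathfrak n$ with $O_K/\mathfrak n\simeq\Z/N$. The quadratic character of $K$ is $\eta$, the order of conductor $g$ is $O_g$, and its ring class field is $K[g]$.
\end{itemize}

\section{Special zero-cycles}\label{s2}

This chapter bounds the orders of Heegner symbols. In \S\ref{ss:symbols} and \S\ref{ss:special} we define the class group and the cycles. In \S\ref{ss:borcherds} we produce integral relations among the cycles, and in \S\ref{ss:sturm} we deduce finite generation. In \S\ref{ss:rational} we show that the cycles are torsion. The application to Heegner points is in \S\ref{ss:heegner}.

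\subsection{The group of symbols}\label{ss:symbols}

For $\gamma\in\GL_2(\Q)$ of positive determinant, let $X_\gamma\subset X_\C$ be the closure of $\{(\psi_1(\gamma z),\psi_2(z)):z\in\fH\}$. These curves are the images of the components of moduli spaces of isogenies, so they are defined over $\Qb$ and are permuted by $G_\Q$. We call a curve in $X_{\Qb}$ \emph{special} if it is some $X_\gamma$ or a fiber of one of the two projections.

\begin{definition}\label{de:T}
For a field $F\subset\Qb$, let $\cT(F)$ be the group of zero-cycles on $X_F$, modulo
\begin{enumerate}
\item the cycles supported on $(E_1\times0)\cup(0\times E_2)$;
\item the divisors of rational functions on integral curves in $X_F$ whose geometric components are special.
\end{enumerate}
\end{definition}

Finite extensions of $F$ induce pullback and pushforward maps. In particular, the kernel of $\cT(F)\to\cT(\Qb)$ is torsion.

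For a number field $F$ and points $P_i\in E_i(F)$, let $\{P_1,P_2\}_F\in\cT(\Q)$ be the pushforward of the point $(P_1,P_2)$. The relations on the fibers show that the class of $(P_1,P_2)$ is additive in each variable. They also give the projection formula
\begin{equation}\label{eq:projection}
\{P_1,P_2\}_{F'}=\{\Tr_{F'/F}P_1,P_2\}_F,\qquad P_1\in E_1(F'),\ P_2\in E_2(F),
\end{equation}
and the same formula with the two factors exchanged.

\subsection{Special cycles}\label{ss:special}

Let $N'$ be a positive multiple of $N$, and put $k=\Q(\mu_{N'})$. Let $Y$ be the affine modular curve over $k$ that classifies elliptic curves with a basis of the $N'$-torsion of Weil pairing $\mathbf e(1/N')$. The first basis vector defines a morphism $Y\to X_0(N)$. We have $(Y\times_kY)(\C)=\Gamma\backslash\fH^2$ with $\Gamma=\Gamma(N')^2$.

Let $V=\Mat_2(\Q)$, with the quadratic form $Q=\det/N'$ and the bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$. It has signature $(2,2)$. The group
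\[\mathbf G=\{(g_1,g_2)\in\GL_2\times\GL_2:\det g_1=\det g_2\}=\GSpin(V)\]
acts by $x\mapsto g_1xg_2^{-1}$. The lattice $L=N'\Mat_2(\Z)$ is even, and its dual is $L^\vee=\Mat_2(\Z)$. Put $\mathcal D=(L^\vee/L)^2$. As a scheme over $\Q$, the surface $Y\times_kY$ is the canonical model of the Shimura variety of $\mathbf G$ of principal level $N'$.

If $(B_1,B_2)$ is the pair of elliptic curves attached to $(z_1,z_2)\in\fH^2$, then the isogenies $B_2\to B_1$ correspond to the $x\in L^\vee$ with $\det x>0$ and $xz_2=z_1$. The degree is $\det x$, and the matrix on the $N'$-torsion is the class of $x$ in $L^\vee/L$.

For $s,r,t\in\frac1{N'}\Z$ with $t>0$ and $4st>r^2$, and for $\mu\in\mathcal D$, consider the pairs $(y,x)\in\mu$ with
\[Q(y)=s,\qquad(x,y)=r,\qquad Q(x)=t.\]
For each of them there is a unique point $z(y,x)=(z_1,z_2)\in\fH^2$ with $yz_2=xz_2=z_1$. Let $Z(s,r,t;\mu)$ be the sum of these points over the $\Gamma$-orbits of pairs. It classifies points $(B_1,B_2)$ with two isogenies of given Gram matrix and given matrices on the $N'$-torsion, so it is a $k$-rational zero-cycle on $Y\times_kY$. Let
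\[a(s,r,t;\mu)\in\cT(k)\]
be the class of its image under $\psi$. For all other triples $(s,r,t)$ we put $a(s,r,t;\mu)=0$. By construction,
\begin{equation}\label{eq:symmetry}
a(s,r,t;\mu_1,\mu_2)=a(t,r,s;\mu_2,\mu_1).
\end{equation}

\begin{theorem}\label{th:bounded}
For fixed $N'$, one positive integer annihilates all the classes $a(s,r,t;\mu)$.
\end{theorem}

The theorem will follow from Propositions \ref{pr:fg} and \ref{pr:torsion}.

\subsection{Integral relations}\label{ss:borcherds}

Let $\Lambda_0$ be the $E_8$ lattice or the Leech lattice. Write $2w$ for its rank and $\theta=\sum_{j\geq0}\theta_jq^j$ for its theta series. Let $\rho$ be the Weil representation of $\Sp_4(\Z)$ on $\C[\mathcal D]$, normalized as for generating series of special cycles \cite[\S3]{Bru15}. Its image is finite and its matrix entries lie in $k$.

Fix $t>0$. For $x\in L^\vee$ with $Q(x)=t$, put $L_x=L\cap x^\perp$, an even lattice of signature $(1,2)$. Given $\mu_1\in L^\vee/L$ and $r$, the projection to $x^\perp$ of $\{y\in\mu_1:(x,y)=r\}$ is either empty or a single coset $\epsilon(\mu_1,r)\in L_x^\vee/L_x$. Let $g=(g_\epsilon)$ be a holomorphic modular form of weight $w+3/2$ for the Weil representation of $L_x$, normalized so that the exponents of $g_\epsilon$ lie in $Q(\epsilon)+\Z$. Put
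\[\Phi_{x,g}(\tau,z)=\sum_{\mu_1,r}g_{\epsilon(\mu_1,r)}(\tau)\,q^{r^2/4t}\,\mathbf e(rz)\,[\mu_1,x+L],\]
where the empty cases are omitted. This is the pairing of $g$ with the theta function of the line $\Q x$. It is therefore a holomorphic Jacobi form of weight $w+2$ and index $t$ for $\rho$; compare \cite{Zha09}.

Let $\cJ_t$ be the span of all the $\Phi_{x,g}$. It is finite-dimensional, and by McGraw's theorem \cite{McG03} it has a basis with integral Fourier coefficients. We regard the coefficient $c(s,r;\mu)$ of $q^s\mathbf e(rz)[\mu]$ as a linear form on $\cJ_t$.

\begin{proposition}\label{pr:relations}
Every finite $\Z$-linear relation among the linear forms $c(s,r;\mu)$ on $\cJ_t$ holds among the classes
\[b(s,r,t;\mu)=12\sum_{j\geq0}\theta_j\,a(s-j,r,t;\mu)\in\cT(k).\]
\end{proposition}

\begin{proof}
We use Borcherds' embedding trick \cite{Bor98}, as in \cite{HMP20}, and keep track of the denominators.

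Consider the smooth curve over $k$ that classifies points $(B_1,B_2)$ of $Y\times_kY$ with an isogeny $B_2\to B_1$ of degree $N't$. Each connected component $C_x$ of this $k$-curve is the canonical model of a Shimura curve for $\GSpin(x^\perp)$, for some $x\in L^\vee$ with $Q(x)=t$. Its level group acts trivially on $L_x^\vee/L_x$, since $L_x^\vee$ is the projection of $L^\vee$. For $d>0$, let $Z_x(d,\epsilon)$ be the special divisor on $C_x$ defined by the vectors of norm $d$ in the coset $\epsilon$. Then $Z(s,r,t;\mu)$ is the sum of the images of the divisors $Z_x(s-r^2/4t,\epsilon(\mu_1,r))$ over the components $C_x$ with $x\in\mu_2$.

Apply the given relation to the forms $\Phi_{x,g}$ for one $x$. We obtain integers $\beta(d,\epsilon)$, indexed by $d\geq0$ and almost all zero, such that $\sum\beta(d,\epsilon)c_g(d,\epsilon)=0$ for the Fourier coefficients of every $g$. It suffices to prove that
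\begin{equation}\label{eq:pic}
12\sum_{d,\epsilon}\beta(d,\epsilon)\sum_{j<d}\theta_jZ_x(d-j,\epsilon)=0\quad\text{in }\Pic(C_x).
\end{equation}
Indeed, the cusps of $C_x$ map to the origin of $X$, and the geometric components of $C_x$ map to special curves.

Put $L'=L_x\oplus\Lambda_0$. It has signature $(2w+1,2)$ and the same discriminant form as $L_x$. By Borcherds' duality theorem \cite[Theorem 3.1]{Bor99}, there is a weakly holomorphic form of weight $1/2-w$ for the dual representation whose coefficient of index $(-d,\epsilon)$ is $\beta(d,\epsilon)+\beta(d,-\epsilon)$ for all $d\geq0$. Its Borcherds product on $L'$ \cite[Theorem 13.3]{Bor98} has weight $\beta(0,0)$ and divisor $\sum_{d>0}\beta(d,\epsilon)Z'(d,\epsilon)$, where the $Z'(d,\epsilon)$ are the special divisors of $L'$. It transforms by a character of the discriminant kernel $\widetilde{\SO}^+(L')$.

This character is trivial. By \cite[Theorem 1.7]{GHS09}, the group $\widetilde{\SO}^+$ of an even lattice is perfect if the lattice contains two hyperbolic planes, a sublattice of rank at least $6$ with odd determinant, and a sublattice of rank at least $5$ with determinant prime to $3$. The sublattice $\Lambda_0$ gives the last two conditions. The first follows from \cite[Corollary 1.13.5]{Nik79}, applied twice, because $L'$ has rank at least $11$ and its discriminant group is generated by three elements.

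Let $\mathcal M$ be the Shimura stack over $\Q$ of $\GSpin(L'_\Q)$, whose level consists of the elements with unit similitude that preserve $L'$ and act trivially on $L'^\vee/L'$. Let $\omega$ be its tautological line bundle. The stack is geometrically connected, since $L'$ contains a hyperbolic plane. We have shown that
\begin{equation}\label{eq:big}
\sum_{d>0}\sum_\epsilon\beta(d,\epsilon)Z'(d,\epsilon)=\beta(0,0)\,\omega
\end{equation}
in $\Pic(\mathcal M_\C)$. The units on $\mathcal M_\C$ are constant by the Koecher principle. By Hilbert's Theorem 90, the identity \eqref{eq:big} therefore holds in $\Pic(\mathcal M)$.

The morphism $C_x\to\mathcal M$ is defined over $\Q$. By the pullback formula \cite[\S6.6]{HMP20}, the class of $Z'(d,\epsilon)$ pulls back to $\sum_{j<d}\theta_jZ_x(d-j,\epsilon)$ plus an integral multiple of $\omega$. The multiple comes from the vectors of $\Lambda_0$, whose divisors contain $C_x$ and have normal bundle $\omega^{-1}$. On $C_x$, the bundle $\omega$ is the tensor product of the Hodge bundles of $B_1$ and $B_2$, so the discriminant trivializes $\omega^{12}$. This proves \eqref{eq:pic}.
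\end{proof}

\subsection{Finite generation}\label{ss:sturm}

In this section $\Lambda_0$ is the $E_8$ lattice, so the forms in $\cJ_t$ have weight $6$. Let $\Xi$ be the finite group generated by the image of $\rho$ and the scalars $\mu_{N'}$. Choose a $\Xi$-stable $O_k$-lattice $\Lambda$ in $k[\mathcal D]$ that contains $O_k[\mathcal D]$. Its dual $\Lambda^*$ is a submodule of finite index in $O_k[\mathcal D]$, and it is stable under the exchange of the two coordinates of $\mathcal D$. For $\varphi\in\Lambda^*$ we define $c(s,r;\varphi)$, and the elements $a(s,r,t;\varphi)$ and $b(s,r,t;\varphi)$ of $\cT(k)\otimes O_k$, by linearity.

The next lemma is an integral form of the vanishing estimates for Jacobi forms that are used in \cite{Aok00}.

\begin{lemma}\label{le:sturm}
The $O_k$-module generated by the linear forms $c(s,r;\varphi)$ on $\cJ_t$, for $\varphi\in\Lambda^*$, is generated by those with $s\leq t/6+1/2$.
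\end{lemma}

\begin{proof}
The module is a lattice in the dual of the space of $k$-rational forms in $\cJ_t$. If the lemma fails, then there are a prime $\mathfrak p\mid p$ of $O_k$ and a form $\Phi\in\cJ_t$, with coefficient vectors $c(s,r)$ in the localization $\Lambda_{(\mathfrak p)}$, such that
\[\Sigma=\{(s,r):c(s,r)\notin\mathfrak p\Lambda_{(\mathfrak p)}\}\]
is non-empty and $\nu=\min\{s:(s,r)\in\Sigma\}$ is larger than $t/6+1/2$. Extend $\mathfrak p$ to a place of $\Qb$.

For $(\alpha,\beta)\in\Q^2$, put
\[\Phi_{\alpha,\beta}(\tau)=q^{t\alpha^2}\Phi(\tau,\alpha\tau+\beta)=\sum_{s,r}c(s,r)\,\mathbf e(r\beta)\,q^{s+r\alpha+t\alpha^2}.\]
Up to a root of unity and an element of $\Xi$, this function depends only on $(\alpha,\beta)$ modulo $\Z^2$, and its weight $6$ transform by $\gamma\in\SL_2(\Z)$ is $\Phi_{(\alpha,\beta)\gamma}$. This follows from the transformation laws of $\Phi$, as in \cite[Theorem 1.3]{EZ85}.

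For $\alpha\in[0,1]$, put $o(\alpha)=\min_{(s,r)\in\Sigma}(s+r\alpha+t\alpha^2)$. The set $\Sigma$ is stable under $(s,r)\mapsto(s+r+t,r+2t)$, by the elliptic transformation law and the stability of $\Lambda$. So each of these quadratic polynomials is at least $\nu$ at $\alpha=0$ and at $\alpha=1$. Hence
\begin{equation}\label{eq:order}
o(\alpha)\geq\nu-t\alpha(1-\alpha).
\end{equation}

Let $R\neq p$ be a large prime, and let $I$ be the set of non-zero pairs $(\alpha,\beta)$ in $(\frac1R\Z\cap[0,1))^2$. We claim that for every pair in $I$, the reduction of $\Phi_{\alpha,\beta}$ is non-zero of order exactly $o(\alpha)$. Since $4st\geq r^2$ on $\Sigma$, only finitely many pairs $(s,r)$ attain the minimum for some $\alpha\in[0,1]$. So the minimum is attained by a single pair, except at finitely many $\alpha$. This proves the claim for $\alpha\neq0$ and large $R$. For $\alpha=0$, the coefficient of $q^\nu$ is the value at $\mathbf e(\beta/N')$ of a fixed Laurent polynomial with non-zero reduction. The reduction of $\mathbf e(\beta/N')$ has order divisible by $R$, so it is not a root for large $R$.

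The residue field of our place is infinite. We can therefore choose a $\mathfrak p$-integral linear form $l$ on $\Lambda$, with algebraic coefficients, whose reduction is non-zero on every $\Xi$-translate of each of these leading coefficients. The twelfth power of
\[\prod_{(\alpha,\beta)\in I}\ \prod_{\xi\in\Xi}l(\xi\Phi_{\alpha,\beta})\]
is a modular form for $\SL_2(\Z)$ with $\mathfrak p$-integral coefficients and non-zero reduction. The order of such a reduction is at most one twelfth of the weight. Since every factor has weight $6$, the average of $o(\alpha)$ over $I$ is at most $1/2$. The average of $\alpha(1-\alpha)$ over $I$ is exactly $1/6$. Now \eqref{eq:order} gives $\nu\leq t/6+1/2$, a contradiction.
\end{proof}

\begin{proposition}\label{pr:fg}
The elements $12\,a(s,r,t;\varphi)$, with $\varphi\in\Lambda^*$, generate a finitely generated $O_k$-module.
\end{proposition}

\begin{proof}
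Since $\cJ_t$ has a rational basis, an $O_k$-linear relation among the $c(s,r;\mu)$ is an $O_k$-linear combination of $\Z$-linear relations. Fix $t$. By Lemma \ref{le:sturm} and Proposition \ref{pr:relations}, every $b(s,r,t;\varphi)$ is a combination of elements $b(s',r',t;\varphi')$ with $s'\leq t/6+1/2$. As $\theta_0=1$, induction on $s$ shows that every $12\,a(s,r,t;\varphi)$ is a combination of elements $12\,a(s',r',t;\varphi')$ with $s'\leq t/6+1/2$.

If $t>3/5$, then $t/6+1/2<t$, and \eqref{eq:symmetry} turns these elements into ones with a smaller third index. By induction on $t\in\frac1{N'}\Z$, the module is generated by the elements with $s\leq3/5$ and $t\leq3/5$. Only finitely many such triples satisfy $4st>r^2$ and $t>0$.
\end{proof}

\subsection{Vanishing with rational coefficients}\label{ss:rational}

\begin{proposition}\label{pr:torsion}
Every class $a(s,r,t;\mu)$ is torsion.
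\end{proposition}

\begin{proof}
Fix a homomorphism $\lambda\colon\cT(\Qb)\to\C$. We must show that it kills these classes. Let $\mathcal S$ be the Schwartz space of $V(\A_f)^2$, with the Weil representation of $\Sp_4(\A_f)\times\mathrm O(V)(\A_f)$. For $\varphi\in\mathcal S$, choose a torsion-free congruence subgroup $\Gamma'\subset\Gamma_0(N)^2$ fixing $\varphi$, and form the series
\[F_\varphi=\frac1{[\Gamma_0(N)^2:\Gamma']}\sum_{(y,x)}\varphi(y,x)\,\lambda\bigl(\psi(z(y,x))\bigr)\,q^{T(y,x)}.\]
The sum is over the $\Gamma'$-orbits of pairs in $V^2$ whose moment matrix $T(y,x)$ is positive definite, and $q^T$ is the usual monomial in genus two. The series does not depend on $\Gamma'$. We prove that $F_\varphi=0$.

\emph{Step 1: modularity.} Consider the vector-valued series with coefficients $\lambda(a(s,r,t;\mu))$, and let $\Phi_t$ be its formal Fourier--Jacobi coefficient of index $t>0$. The space $\cJ_t$ is cut out by finite $\Z$-linear relations, so $\theta\Phi_t\in\cJ_t$ by Proposition \ref{pr:relations}, for both choices of $\Lambda_0$. If $\theta$ is the theta series of $E_8$, that of the Leech lattice is $\theta^3-720\Delta$, and the two have no common zero. Hence $\Phi_t$ is a holomorphic Jacobi form of weight $2$.

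A formal series of Jacobi forms with the symmetry \eqref{eq:symmetry} is a Siegel modular form, by \cite[Theorem 1.2]{Bru15} or \cite{WR15}. So our series is a Siegel modular form of weight $2$ for $\rho$. Replacing $N'$ by $N'j^2$ replaces $L$ by $jL$, up to isometry. Thus every $F_\varphi$ is a Siegel modular form, and $\varphi\mapsto F_\varphi$ is equivariant for $\Sp_4(\Z)$. It is equivariant for the rational Siegel parabolic subgroup by the shape of the series, and hence for $\Sp_4(\Q)$. All singular Fourier coefficients vanish. We obtain an $\Sp_4(\A_f)$-equivariant map from $\mathcal S$ to the space of holomorphic cusp forms of weight $2$ on $\Sp_4(\A)$.

\emph{Step 2: Hecke eigenvalues.} Suppose that this map is non-zero. Let $U\subset\mathbf G(\widehat\Z)$ be the group of pairs that are upper triangular modulo $N$. The map is invariant under $\Gamma_0(N)^2$, which is dense in the kernel of $\det\colon U\to\widehat\Z^\times$. So there is a $\varphi$ with $F_\varphi\neq0$ on which $U$ acts by $\chi\circ\det$, for a Dirichlet character $\chi$. Scalars act trivially on $V$, so $\chi^2=1$.

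Let $p\nmid2N'$ be a prime at which $\varphi$ is the standard unramified vector. Let $h=(h_1,h_2)\in\mathbf G(\Q)$ be a pair of positive integral diagonal matrices of determinant $p^j$, and let $h_p$ be its image in $\mathbf G(\Q_p)$. A change of variables shows that $F_{h_p\varphi}$ is $\chi(p)^j$ times the series obtained from $F_\varphi$ by replacing $\psi(z)$ with $\psi(hz)$. As $\varphi$ is invariant under $\Gamma_0(N)^2$, we may average $\lambda(\psi(h\gamma z))$ over $\gamma\in\Gamma_0(N)^2$. The class of a point in $\cT(\Qb)$ is additive in each coordinate, so the average is
\[\frac{a_1(h_1)a_2(h_2)}{\deg h_1\deg h_2}\,\lambda(\psi(z)).\]
Here $\deg h_i$ is the degree of the Hecke operator of $h_i$, and $a_i(h_i)$ is its eigenvalue on $E_i$. The double coset of $h_p$ in $\mathbf G(\Q_p)$ has degree $\deg h_1\deg h_2$, and its cosets contribute equally by the invariance under the kernel of $\det$. So this double coset multiplies $F_\varphi$ by $\chi(p)^ja_1(h_1)a_2(h_2)$.

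These are the eigenvalues of the unramified representation of $\SO(V)(\Q_p)$ whose Satake parameter is $\chi(p)$ times the tensor product of the parameters of $\pi_1$ and $\pi_2$. By the unramified theta correspondence \cite{Ral82}, the form $F_\varphi$ is a Hecke eigenform at $p$, and its parameter in $\SO_5(\C)$ is obtained by adjoining the eigenvalue $1$. Let $\Pi$ be an irreducible summand of the cuspidal representation generated by $F_\varphi$. For a large finite set $S$ of places, its standard $L$-function is
\[L^S(s,\Pi)=\zeta^S(s)\,L^S(s,\pi_1\times\pi_2\otimes\chi).\]
The second factor does not vanish at $s=1$ \cite{Sha81}, so $L^S(s,\Pi)$ has a pole there.

\emph{Step 3: the sign.} By the theorem of Kudla and Rallis \cite[Theorem 7.2.5]{KR94}, such a pole implies that $\Pi$ has a non-zero global theta lift to $\mathrm O(V')$, for some four-dimensional quadratic space $V'$ over $\Q$ of trivial discriminant. After changing the sign of the form if necessary, $\Pi_v$ is a quotient of the Weil representation of $V'_v$ for every place $v$.

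An irreducible representation of $\Sp_4(\Q_v)$ cannot be such a quotient for two non-isometric four-dimensional spaces of trivial discriminant. Indeed, the first occurrence indices in two different Witt towers of even dimension and trivial discriminant add up to at least $12$; see \cite{SZ15}, whose last section treats $v=\infty$.

By Step 1, $\Pi_p$ is a quotient of the Weil representation of the split space $V\otimes\Q_p$ for every prime $p$. The lowest weight module $\Pi_\infty$ of weight $2$ is a quotient of the Weil representation of a definite space of dimension four, where it is generated by the Gaussian. So $V'$ is split at every prime and definite at infinity. But $V'$ is similar to the norm form of a quaternion algebra, which would then be ramified at exactly one place. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounded}]
The module in Proposition \ref{pr:fg} is torsion by Proposition \ref{pr:torsion}, so it is finite. The theorem follows because $\Lambda^*$ has finite index in $O_k[\mathcal D]$ and $\cT(k)$ injects into $\cT(k)\otimes O_k$.
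\end{proof}

\subsection{Heegner symbols}\label{ss:heegner}

Let $g$ be prime to $N$. A \emph{Heegner point of conductor $g$} is a point $z=(B,B[\mathfrak n\cap O_g])$ of $X_0(N)$, where $\End B=O_g$ acts on $\operatorname{Lie}B$ through the inclusion $K\subset\C$. These points form a torsor under $\Pic(O_g)=\Gal(K[g]/K)$. For $\varsigma\in\Gal(K[g]/K)$, the \emph{Heegner symbol}
\[S_g(\varsigma)=\{\psi_1(\varsigma z),\psi_2(z)\}_{K[g]}\in\cT(\Q)\]
does not depend on $z$. It is the image of a closed point of $X_0(N)^2$ with residue field $K[g]$.

\begin{proposition}\label{pr:heegner}
For every $j\geq0$, one positive integer annihilates all the symbols $S_g(\varsigma)$ for which $g$ has at most $j$ prime factors, counted with multiplicity.
\end{proposition}

\begin{proof}
We take $N'=N$. Let $B_2$ be the curve underlying $z$. Choose an ideal $\mathfrak m\subset O_g$ of prime norm $m\nmid gN$ such that $\varsigma z$ is the image of $z$ under the isogeny $u\colon B_2\to B_1=B_2/B_2[\mathfrak m]$. Write $O_g=\Z[\varpi]$ with $\mathfrak m=\Z m+\Z\bar\varpi$. Then $\bar\varpi$ factors through $u$, so $\varpi=u^\vee v$ for a unique isogeny $v\colon B_2\to B_1$. Lift $(\varsigma z,z)$ to $Y\times_kY$. With the isogenies $(v,u)$, it becomes a point of some cycle $Z=Z(s,r,t;\mu)$.

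Let $(B_1',B_2',v',u')$ be any point of $Z$. The endomorphism $u'^\vee v'$ has the same trace and degree as $\varpi$, and the same matrix on the $N$-torsion. It defines an embedding $\iota\colon O_g\to\End B_2'$, so $\End B_2'\simeq O_{g'}$ for some $g'\mid g$. The equality of matrices shows that the $\Gamma_0(N)$-structure of $B_2'$ is the kernel of $\iota(\mathfrak n\cap O_g)$, and that $u'$ carries it to the $\Gamma_0(N)$-structure of $B_1'$. The kernel of $u'$ has order $m$ and is killed by $\iota(\bar\varpi)=v'^\vee u'$, so it is the kernel of $\iota(\mathfrak m)$.

Therefore the image of this point in $X_0(N)^2$ is $(\varsigma z',z')$ for a Heegner point $z'$ of conductor $g'$, or the complex conjugate of such a pair, according to the action of $\iota$ on the Lie algebra. Pushing $Z$ forward to $\Q$, we find that its class in $\cT(\Q)$ is
\[\sum_{g'\mid g}m_{g'}\,S_{g'}(\varsigma|_{K[g']})\]
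for integers $m_{g'}\geq0$, with $m_g\geq1$.

Above a given point of $Y\times_kY$ there are at most two choices for $\iota$. Each of them determines $u'$ up to sign, and then $v'$. Hence $m_g\leq4[k:\Q]\,|\SL_2(\Z/N)|^2$, a bound independent of $g$ and $\varsigma$. The proposition follows from Theorem \ref{th:bounded} by induction on $j$.
\end{proof}

\section{A reciprocity law}\label{s3}

Throughout this chapter we fix $n$, an extension $W$ as in Definition \ref{de:selmer}, and splittings of $W$ at the primes dividing $N$. We put $A_i=E_i[n]$. In \S\ref{ss:pairing} we define a pairing on points. In \S\ref{ss:invariance} we show that it respects the relations of Definition \ref{de:T}, and in \S\ref{ss:derivative} we compute it on a Kolyvagin derivative.

\subsection{The pairing}\label{ss:pairing}

Cohomology of schemes is flat cohomology; for $\Gm$ it agrees with \'etale cohomology. In this chapter, local fields are the fraction fields of henselizations. This does not change their Galois groups or their Brauer groups.

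For a scheme $Z$ over $\Z[1/N]$, let $\rH^i_N(Z,-)$ be the cohomology of the mapping fiber of
\[\mathrm R\Gamma(Z,-)\to\bigoplus_{v\mid N}\mathrm R\Gamma(Z_{\Q_v},-).\]
We use the same notation with other integers in place of $N$. For a totally imaginary number field $F$, put $U_F=\Spec O_F[1/N]$. Then $\rH^i_N(U_F,-)$ is cohomology with compact support, and there is a trace isomorphism
\[\tr_F\colon\rH^3_N(U_F,\Gm)\to\Q/\Z.\]
It is compatible with norms and with shrinking $U_F$, and on local Brauer groups it is the sum of the invariants. For these facts and for cup products, see \cite[II.2 and III.0]{Mil06} and \cite{DH19}.

The local splittings lift the connecting homomorphism of \eqref{eq:W} to a homomorphism
\[\delta\colon\rH^1(Z,A_1)\to\rH^2_N(Z,A_2),\]
which is functorial in $Z$. For $P\in E_i(Z)$, let $\kappa(P)\in\rH^1(Z,A_i)$ be the class of the torsor $[n]^{-1}P$. Using the Weil pairing $\mathrm e_n$ of $A_2$, define
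\[\langle P_1,P_2\rangle_F=\tr_F\bigl(\delta\kappa(P_1)\cup\kappa(P_2)\bigr),\qquad P_i\in E_i(F)=E_i(U_F).\]
This is the trace of the pullback, along $(P_1,P_2)$, of the class
\[\Theta=\delta\kappa(\mathrm{pr}_1)\cup\kappa(\mathrm{pr}_2)\in\rH^3_N(X,\Gm).\]
Evaluation at closed points gives a homomorphism $\vartheta$ from the group of zero-cycles of $X_K$ to $\Q/\Z$.

\subsection{Invariance under the relations}\label{ss:invariance}

Let $C$ be a smooth projective curve over a field, with a morphism $(\alpha_1,\alpha_2)\colon C\to X$. We call it \emph{degenerate} if the homomorphism $\alpha_{2*}\alpha_1^*\colon E_1\to E_2$ is zero, or equivalently if its dual $\alpha_{1*}\alpha_2^*$ is zero. Over an algebraically closed field, this property of an integral curve depends only on its image in $X$.

\begin{lemma}\label{le:degenerate}
Every irreducible component of the reduction of a special curve, at a place of $\Qb$ above a prime $p\nmid N$, is degenerate.
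\end{lemma}

\begin{proof}
This is clear for the fibers of the projections. Consider $X_\gamma$, with $\gamma$ integral. Write $\gamma=\gamma_1\gamma'$ with integral factors, where $\gamma_1$ is upper triangular of determinant $p^j$ and $\det\gamma'$ is prime to $p$. The connected modular curve $C'$ of full level $N\det\gamma'$ has good reduction at our place. Let $\alpha_1',\alpha_2'$ be the maps $z\mapsto\psi_1(\gamma'z)$ and $z\mapsto\psi_2(z)$ on it. By (E2), the homomorphism $\alpha'_{1*}\alpha_2'^*$ is zero in characteristic zero, and hence also after reduction.

The curve $X_\gamma$ is contained in the image under $\psi$ of the correspondence $\{(z_1,z):z_1\in\mathrm T_{p^j}(\gamma'z)\}$. By the Eichler--Shimura relation, the reduction of $\mathrm T_{p^j}$ is supported on graphs of powers of Frobenius and their transposes. So each component of the reduction of $X_\gamma$ is the image of a curve $(C,\alpha_1,\alpha_2)$ that has a finite map $h$ to the reduction of $C'$ with
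\[\Fr^a\circ\alpha_1=\Fr^b\circ\alpha_1'\circ h,\qquad\alpha_2=\alpha_2'\circ h\]
for some $a,b\geq0$. Then $\Fr^a\circ\alpha_{1*}\alpha_2^*=\deg h\cdot\Fr^b\circ\alpha'_{1*}\alpha_2'^*=0$. As $\Fr^a$ is an isogeny, $C$ is degenerate.
\end{proof}

For a smooth projective curve $C$ over a finite field $\F$, the degree of line bundles induces a map $d_C\colon\rH^3(C,\Gm)\to\rH^2(\F,\Z)$. It is compatible with norms along finite maps of curves.

\begin{lemma}\label{le:vertical}
If $C\to X$ is a degenerate integral curve over a finite field $\F$, then $2\,d_C(\Theta|_C)=0$.
\end{lemma}

\begin{proof}
If $\alpha_1$ is not finite, it factors through the spectrum of a finite field $\F'$. Then $\delta\kappa(\alpha_1)=0$, because $\rH^2(\F',A_2)=0$.

Suppose that $\alpha_1$ is finite, and put $\xi=\delta\kappa(\mathrm{id})\in\rH^2(E_{1,\F},A_2)$. For $P\in E_2(Z)$, the cup product with $\kappa(P)$ is, up to a universal sign, the composite
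\[\rH^2(Z,A_2)\to\rH^2(Z,E_2)\to\rH^3(Z,\Gm).\]
The second arrow is the connecting map of the extension of $E_2$ by $\Gm$ attached to $P$. Take the extension over $C$ attached to $\alpha_2$. Apply Weil restriction along $\alpha_1$, pull back to $E_2$, and push out by the norm. The result is the extension attached to the trace $P=\Tr_{\alpha_1}(\alpha_2)\in E_2(E_{1,\F})$. Therefore
\[d_C(\Theta|_C)=d_C\bigl(\alpha_1^*\xi\cup\kappa(\alpha_2)\bigr)=d_{E_1}\bigl(\xi\cup\kappa(P)\bigr).\]
The morphism $P$ is a translate of $\alpha_{2*}\alpha_1^*$, so it is constant. The automorphism $-1$ of $E_1$ preserves $d_{E_1}$ and $\kappa(P)$, and changes the sign of $\xi$. Hence the right side equals its negative.
\end{proof}

\begin{proposition}\label{pr:invariance}
The homomorphism $2\vartheta$ factors through $\cT(K)$. Consequently, if $F\supset K$ and an integer $e$ annihilates $\{P_1,P_2\}_F\in\cT(\Q)$, then $4e\,\langle P_1,P_2\rangle_F=0$.
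\end{proposition}

\begin{proof}
The cycles in Definition \ref{de:T} (1) are killed because $\kappa(0)=0$. Take a curve as in Definition \ref{de:T} (2). Let $\pi\colon\mathcal C\to U_K$ be a regular projective flat model of its normalization, with a morphism to $X$. We have $\mathrm R^i\pi_*\Gm=0$ for $i\geq2$ in the \'etale topology \cite[Corollaire 3.2]{Gro68}. So $\mathrm R\pi_*\Gm[1]$ is the two-term complex that corresponds to the Picard stack of $\mathcal C/U_K$.

For a divisor $Z$ on $\mathcal C$, the Deligne pairing \cite[\S6]{Del87} with $\mathcal O(Z)$ defines a morphism
\[\varepsilon_Z\colon\mathrm R\pi_*\Gm\to\Gm\]
in the derived category of $U_K$. It is additive in $Z$ and vanishes for principal divisors. Regard the pullback of $\Theta$ as an element of $\rH^3_N(U_K,\mathrm R\pi_*\Gm)$, and put $I(Z)=\tr_K(\varepsilon_Z\Theta)$.

If $Z$ is a horizontal prime divisor, then $\varepsilon_Z$ is restriction to $Z$ followed by the norm. So $I(Z)$ is the value of $\vartheta$ on the image of the generic fiber of $Z$.

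If $Z$ is a component of the fiber above a place $v$, then the pairing of a line bundle $\mathcal L$ with $\mathcal O(Z)$ is canonically $\mathcal O(\deg(\mathcal L|_Z)\cdot v)$. So $\varepsilon_Z$ factors through the degree map $\mathrm R\pi_*\Gm\to i_{v*}\Z[-1]$ of the normalization $C$ of $Z$. Thus $I(Z)$ is the image of $d_C(\Theta|_C)$ under a homomorphism. Lemmas \ref{le:degenerate} and \ref{le:vertical} give $2I(Z)=0$.

Since $I$ vanishes on principal divisors, the first assertion follows. For the second, the pullback of $\{P_1,P_2\}_F$ to $X_K$ is a sum of two cycles, one for each embedding of $K$ in $F$. On each of them $\vartheta$ takes the value $\langle P_1,P_2\rangle_F$.
\end{proof}

\subsection{The derivative of a Heegner symbol}\label{ss:derivative}

Fix $f$ prime to $N$, a Heegner point $z$ of conductor $f$, and $\varsigma\in\Gal(H/K)$, where $H=K[f]$. Put
\[y_1=\psi_1(\varsigma z),\qquad y_2=\psi_2(z).\]

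\begin{definition}
A prime $\ell\nmid nNf$ is \emph{$n$-admissible} if it splits completely in $H$ and $n$ divides each of $\ell-1$, $n_1=\#E_1(\F_\ell)$ and $n_2=\#E_2(\F_\ell)$.
\end{definition}

Let $\ell$ be $n$-admissible, and write $\ell=\mathfrak l\bar{\mathfrak l}$ in $K$. For a place $\lambda\mid\ell$ of $H$, put $\eta(\lambda)=1$ if $\lambda\mid\mathfrak l$ and $\eta(\lambda)=-1$ otherwise. Define
\[\mathtt t_\lambda\colon E_i(H)\to E_i(\F_\ell)[n]=A_i(\Q_\ell),\qquad y\mapsto\frac{n_i}{n}\,(y\bmod\lambda).\]
Define also a bilinear map
\[\mathtt b_\ell\colon A_1(\Q_\ell)\times A_2(\Q_\ell)\to\mu_n,\qquad\mathtt b_\ell(t_1,t_2)=\mathrm e_n\bigl((\Fr_\ell-1)\tilde t_1,t_2\bigr),\]
where $\tilde t_1$ is a geometric point of $W$ above $t_1$. The choice of $\tilde t_1$ does not matter, since $\Fr_\ell$ fixes $t_2$ and $\mu_n$.

Put $H'=K[f\ell]$. The group $\Gal(H'/H)=(O_K/\ell)^\times/\F_\ell^\times$ is cyclic of order $\ell-1$; fix a generator $\sigma$. The extension is totally ramified at every $\lambda\mid\ell$ and unramified elsewhere. Extend $\varsigma$ to $H'$. There is a Heegner point $z'$ of conductor $f\ell$ such that
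\[\mathrm T_\ell z=2z+\sum_{j=0}^{\ell-2}\sigma^jz',\]
because the Frobenius elements of $\mathfrak l$ and $\bar{\mathfrak l}$ are trivial on $H$. Put
\[P_1=\psi_1(\varsigma z')-y_1,\qquad P_2=\psi_2(z')-y_2,\qquad\mathrm D=\sum_{j=1}^{\ell-2}j\sigma^j.\]
The formula for $\mathrm T_\ell z$ gives
\begin{equation}\label{eq:trace}
\Tr_{H'/H}P_i=\bigl(a_\ell(E_i)-2-(\ell-1)\bigr)y_i=-n_iy_i.
\end{equation}
At a place above $\ell$, the reduction $\bar z$ is rational over $\F_\ell$, so $\mathrm T_\ell\bar z=(\ell+1)\bar z$ by the Eichler--Shimura relation. Thus $z'$ and $z$ have the same reduction, and so do $\varsigma z'$ and $\varsigma z$. It follows that \emph{$P_1$ and $P_2$ reduce to zero at every place above $\ell$}.

\begin{theorem}\label{th:reciprocity}
The element $\langle\mathrm DP_1,P_2\rangle_{H'}$ of $\Q/\Z$ has the same order as
\begin{equation}\label{eq:product}
\prod_{\lambda\mid\ell}\mathtt b_\ell\bigl(\mathtt t_\lambda(y_1),\mathtt t_\lambda(y_2)\bigr)^{\eta(\lambda)}\in\mu_n.
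\end{equation}
\end{theorem}

\begin{proof}
Let $U$ and $U'$ be obtained from $U_H$ and $U_{H'}$ by inverting $\ell$, so that $U'\to U$ is a cyclic \'etale cover. The signs $\pm$ below do not depend on $\lambda$.

\emph{The first variable.} We have $(\sigma-1)\mathrm D=\ell-1-\Tr_{H'/H}$. By \eqref{eq:trace},
\[(\sigma-1)\mathrm DP_1=nR,\qquad R=\frac{\ell-1}{n}P_1+\frac{n_1}{n}y_1,\qquad\Tr_{H'/H}R=0.\]
So $x\mapsto\sigma x-R$ is a descent datum on the torsor $[n]^{-1}\mathrm DP_1$. It defines a class $a\in\rH^1(U,A_1)$ that restricts to $\kappa(\mathrm DP_1)$.

Above $\lambda$, let $x$ be the unique point in the kernel of reduction with $nx=\mathrm DP_1$. Then $\sigma x-R-x$ is an $n$-torsion point that reduces to $-\mathtt t_\lambda(y_1)$. Hence
\begin{equation}\label{eq:local}
a|_{H_\lambda}=-\nu_\lambda\cup\mathtt t_\lambda(y_1),
\end{equation}
where $\nu_\lambda\colon G_{H_\lambda}\to\Gal(H'/H)\to\Z/n$ is the character that sends $\sigma$ to $1$.

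\emph{The second variable.} Trivialize the torsor $[n]^{-1}P_2$ at each place above $\ell$ by its unique point in the kernel of reduction. This gives a class $b\in\rH^1_\ell(U',A_2)$ whose image in $\rH^1(U_{H'},A_2)$ is $\kappa(P_2)$. Its corestriction to $U$ is the torsor $[n]^{-1}(-n_2y_2)$, trivialized above $\ell$ in the same way. That torsor has the global point $-(n_2/n)y_2$, which differs from the local trivialization at $\lambda$ by $\mathtt t_\lambda(y_2)$. So $\pm\cor b$ is the image of $(\mathtt t_\lambda(y_2))_\lambda$ under the boundary map
\[\bigoplus_{\lambda\mid\ell}\rH^0(H_\lambda,A_2)\to\rH^1_\ell(U,A_2).\]

\emph{The cup product.} We use the product $\rH^2_N\times\rH^1_\ell\to\rH^3_{N\ell}$, the projection formula and \eqref{eq:local}. They give
\begin{align*}
\langle\mathrm DP_1,P_2\rangle_{H'}&=\tr_{H'}(\delta a|_{U'}\cup b)=\tr_H(\delta a\cup\cor b)\\
&=\pm\sum_{\lambda\mid\ell}\inv_\lambda\bigl(\nu_\lambda\cup\delta\mathtt t_\lambda(y_1)\cup\mathtt t_\lambda(y_2)\bigr).
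\end{align*}
In the last line, $\delta$ is the connecting map $\rH^0(\Q_\ell,A_1)\to\rH^1(\Q_\ell,A_2)$. The class $\delta\mathtt t_\lambda(y_1)\cup\mathtt t_\lambda(y_2)\in\rH^1(\Q_\ell,\mu_n)$ is unramified, and its value at $\Fr_\ell$ is $\mathtt b_\ell(\mathtt t_\lambda(y_1),\mathtt t_\lambda(y_2))$. So it is the Kummer class of a unit $u_\lambda$ such that $u_\lambda^{(\ell-1)/n}$ is congruent to this value modulo $\ell$. The invariant at $\lambda$ is $\pm\frac1n\nu_\lambda(\rec u_\lambda)$, where $\rec$ is the local reciprocity map.

The homomorphism $\nu_\lambda\circ\rec\colon\F_\ell^\times\to\Z/n$ is surjective and depends only on the prime of $K$ below $\lambda$. The two homomorphisms for $\mathfrak l$ and $\bar{\mathfrak l}$ add up to zero, because the diagonal $\F_\ell^\times$ is trivial in $\Gal(H'/H)$. The sum is therefore the image of \eqref{eq:product} under an isomorphism $\mu_n\simeq\frac1n\Z/\Z$.
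\end{proof}

\begin{corollary}\label{co:killed}
There is an integer $e_1\geq1$, independent of $n$, $W$ and $\ell$, that annihilates \eqref{eq:product}.
\end{corollary}

\begin{proof}
By additivity and \eqref{eq:projection}, the symbol $\{\mathrm DP_1,P_2\}_{H'}$ is an integral combination of $S_f(\varsigma)$ and the symbols $S_{f\ell}(\sigma^j\varsigma)$. Apply Proposition \ref{pr:heegner}, Proposition \ref{pr:invariance} and Theorem \ref{th:reciprocity}.
\end{proof}

\section{Bounding Selmer groups}\label{s4}

We choose the Heegner points in \S\ref{ss:choice} and describe the relevant Galois group in \S\ref{ss:galois}. Theorem \ref{th:uniform} is proved in \S\ref{ss:proof}, and its consequences are deduced in \S\ref{ss:application}.

\subsection{Choice of Heegner points}\label{ss:choice}

\begin{lemma}\label{le:nonzero}
The data $f$, $z$ and $\varsigma$ of \S\ref{ss:derivative} can be chosen so that
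\[\Omega=\sum_{g\in\Gal(H/\Q)}\eta(g)\,gy_1\otimes gy_2\in E_1(H)\otimes E_2(H)\]
has infinite order.
\end{lemma}

\begin{proof}
Let $p_0$ be an odd prime that does not divide $N$, the discriminant of $K$, or its class number. Cornut and Vatsal \cite[Theorem 1.5]{CV07} prove that for each $i$ and every large $j$, there is a ring class character $\chi$ of conductor $p_0^j$ and of $p_0$-power order with $L'(E_i/K,\chi,1)\neq0$. Take $f=p_0^j$ with $j$ large. By the Gross--Zagier formula \cite[Theorem 1.1]{CST14}, the corresponding component of $\psi_i(z)$ in $E_i(H)\otimes\C$ is non-zero.

The $p_0$-part of $\Gal(H/K)$ is cyclic, so all characters of conductor $f$ and of $p_0$-power order are conjugate under $\operatorname{Aut}(\C)$. For every such character $\chi$, and for both $i$, the $\chi$-component $x_i^\chi$ of $\psi_i(z)$ is therefore non-zero.

Regard $\Omega$ as a function of $\varsigma$, and let $\mathbf c\in\Gal(H/\Q)$ be complex conjugation. The coefficient of $\chi(\varsigma)$ in the Fourier expansion of $\Omega$ is
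\[[H:K]\,\bigl(x_1^\chi\otimes x_2^{\chi^{-1}}-\mathbf cx_1^\chi\otimes\mathbf cx_2^{\chi^{-1}}\bigr).\]
Here $\mathbf cx_1^\chi$ lies in the $\chi^{-1}$-eigenspace, and $\chi\neq\chi^{-1}$. So the coefficient is non-zero, and the lemma holds for some $\varsigma$.
\end{proof}

Fix such data. Choose free subgroups $\Lambda_i\subset E_i(H)$ of finite index, and a positive multiple $\Omega'$ of $\Omega$ that lies in $\Lambda_1\otimes\Lambda_2$. Choose homomorphisms $l_i\colon\Lambda_i\to\Z$ such that
\[m_0=(l_1\otimes l_2)(\Omega')>0.\]

\subsection{The Galois image}\label{ss:galois}

Let $\widehat T_i$ be the adelic Tate module of $E_i$, with a basis $v_i,v_i'$ over $\widehat\Z$. Let $H_\infty$ be the field generated over $H$ by the torsion points of $E_1$ and $E_2$ and by all division points of $\Lambda_1$ and $\Lambda_2$. A compatible choice of division points embeds $\cG=\Gal(H_\infty/H)$ into
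\[\bigl(\Hom(\Lambda_1,\widehat T_1)\oplus\Hom(\Lambda_2,\widehat T_2)\bigr)\rtimes\mathbf G(\widehat\Z).\]
The image in $\mathbf G(\widehat\Z)$ is open, by \cite[Th\'eor\`eme 6]{Ser72} and the isogeny theorem \cite{Fal83}. By (E1) and (E2), a pair of bases of the $\Lambda_i$ is a point that generates a Zariski dense subgroup of $E_1^{\operatorname{rk}\Lambda_1}\times E_2^{\operatorname{rk}\Lambda_2}$. Hence the intersection of $\cG$ with the first factor is open in it, by the Kummer theory of \cite[Theorem 1]{Ber88}. So we may fix an even integer $a\geq2$ such that $\cG$ contains every element of the semidirect product that is trivial modulo $a$.

\begin{lemma}\label{le:inflation}
For every $n$, the group $\rH^1(\cG,M_n)$ is annihilated by $a^3$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ and $\cG_0$ be the kernel and the image of $\cG\to\mathbf G(\widehat\Z)$. Since $a$ is even, there is $u\in\widehat\Z^\times$ with $u-1\in a\widehat\Z^\times$. The scalar $(u,u)\in\cG$ acts on $\mathcal K$ by $u$ and acts trivially on $M_n$. So $a$ annihilates $\Hom_\cG(\mathcal K,M_n)$.

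It remains to show that $a^2$ annihilates $\rH^1(\cG_0,M_n)$. Let $\cG_1$ and $\cG_2$ be the intersections of $\cG_0$ with $\SL_2(\widehat\Z)\times1$ and $1\times\SL_2(\widehat\Z)$. They are normal and commute with each other. Each $\cG_i$ contains the two elementary matrices with off-diagonal entry $a$. Hence $a$ annihilates $(B\otimes A_i)^{\cG_i}$ for every $\Z/n$-module $B$ with trivial action. In particular, $a$ annihilates both
\[M_n^{\cG_1}\qquad\text{and}\qquad\rH^1(\cG_1,M_n)^{\cG_2}=\bigl(\rH^1(\cG_1,\Hom(A_1,\Z/n))\otimes A_2\bigr)^{\cG_2}.\]
The inflation--restriction sequence for $\cG_1\subset\cG_0$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:uniform}}\label{ss:proof}

Choose $\gamma_0\in G_H$ such that, for $i=1,2$,
\[\gamma_0v_i=v_i,\qquad\gamma_0v_i'=v_i'+av_i,\]
and such that the Kummer cocycle of every $y\in\Lambda_i$ takes the value $a\,l_i(y)v_i'$ at $\gamma_0$. All choices made so far are independent of $n$.

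Take an element of $\Sel_N(n)$, given by an extension $W$. A $\Z/n$-linear section $\mathrm s$ of $W(\Qb)\to A_1(\Qb)$ gives the representing cocycle $c(g)=g\,\mathrm s\,g^{-1}-\mathrm s$.

Let $h\in G_{H_\infty}$. Consider a finite Galois extension of $\Q$ that contains $H$, the field of definition of the points of $W$, and the $n$-division points of the $\Lambda_i$. By the Chebotarev density theorem, it has an unramified place, above a prime $\ell\nmid nNf$, whose Frobenius element is the image of $h\gamma_0$. Let $\lambda$ be the induced place of $H$. The prime $\ell$ is $n$-admissible, because $h\gamma_0$ fixes $H$ and acts unipotently on $A_1$ and $A_2$.

We compute $\mathtt t_\lambda(y)$ for $y\in\Lambda_i$. Let $x$ be the chosen $n$-division point of $y$. On the reduction of $E_i$ we have $n_i=(\Fr^\vee-1)(\Fr-1)$, and $\Fr^\vee$ acts on $A_i$ by $\ell\gamma_0^{-1}=\gamma_0^{-1}$. Therefore
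\[\mathtt t_\lambda(y)=n_i\bar x=(\gamma_0^{-1}-1)\bigl(a\,l_i(y)v_i'\bigr)=-a^2l_i(y)\,v_i.\]
The places above $\ell$ are the conjugates of $\lambda$ under $\Gal(H/\Q)$. So the product \eqref{eq:product} is, up to inversion, the image of $\Omega$ under $\mathtt b_\ell\circ(\mathtt t_\lambda\otimes\mathtt t_\lambda)$. The image of $\Omega'$ is $\mathtt b_\ell(v_1,v_2)^{a^4m_0}$, and $\mathtt b_\ell(v_1,v_2)=\mathrm e_n(c(h\gamma_0)v_1,v_2)$. Put $e_2=e_1a^4m_0$. Corollary \ref{co:killed} gives
\[\mathrm e_n\bigl(e_2\,c(h\gamma_0)v_1,v_2\bigr)=1.\]
We have $c(h\gamma_0)=c(h)+c(\gamma_0)$. Comparing with the case $h=1$, we get
\[\mathrm e_n\bigl(e_2\,c(h)v_1,v_2\bigr)=1\qquad\text{for all }h\in G_{H_\infty}.\]

Identify $M_n$ with the group of bilinear maps $A_1\times A_2\to\mu_n$. The subgroup $e_2\,c(G_{H_\infty})$ is stable under $\cG$, and its elements are trivial on $(v_1,v_2)$. Applying the elementary matrices $v_i\mapsto v_i+av_i'$, we see that they are also trivial on $(av_1',v_2)$, $(v_1,av_2')$ and $(av_1',av_2')$. Hence $a^2e_2c$ vanishes on $G_{H_\infty}$, and its restriction to $G_H$ is inflated from $\cG$. By Lemma \ref{le:inflation} and corestriction, the class of $c$ is annihilated by
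\[e=[H:\Q]\,a^5e_2,\]
which does not depend on $n$ or $W$. \qed

\subsection{Application to Bloch--Kato Selmer groups}\label{ss:application}

\begin{lemma}\label{le:bad}
Suppose that (E3) holds, and let $v\mid N_1N_2$. The group $\rH^0(\Q_v,V_p/T_p)$ is finite for every $p\neq v$, and it is zero for all but finitely many $p$.
\end{lemma}

\begin{proof}
The restrictions of $V_pE_1$ and $V_pE_2$ to $G_{\Q_v}$ are not isomorphic. This follows from (E3) if $v$ divides both conductors, and is clear otherwise.

Suppose that there is an equivariant map $V_pE_1\to V_pE_2$ of rank one. In the potentially multiplicative case, the only stable line has weight $-2$ and the quotient has weight $0$. In the potentially good case, the representation is semisimple of weight $-1$. So both curves have potentially good reduction. The two representations then share a character and have the same determinant, so they are isomorphic, a contradiction. Thus $\rH^0(\Q_v,V_p)=0$, which gives the finiteness.

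Let $F/\Q_v$ be a finite Galois extension over which both curves are semistable. Suppose that $p\nmid2v[F:\Q_v]$, and that $p$ does not divide the valuation in $F$ of a non-integral $j(E_i)$. The Tate uniformization then shows that $(T_p/p)^{I_v}=T_p^{I_v}/p$, where $I_v$ is the inertia group. The determinant of $1-\Fr_v$ on $V_p^{I_v}$ is a non-zero rational number independent of $p$, so it is a $p$-adic unit for almost all $p$. For such $p$ we have $\rH^0(\Q_v,T_p/p)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sha}]
Take $N=N_1N_2$ and $p\nmid2N$. An element of $\rH^1_f(\Q,V_p/T_p)$ of order $n$ is the image of a class $c\in\rH^1(\Q,M_n)$, where $M_n=T_p/n$. We examine $c$ locally.

At a prime not dividing $Np$, the class $c$ is unramified, because $V_p/T_p$ is unramified and divisible.

At $p$, the class $c$ is the reduction of an element of $\rH^1(\Q_p,T_p)$ that maps into $\rH^1_f(\Q_p,V_p)$. This element is an extension of $T_pE_1$ by $T_pE_2$ that is crystalline with Hodge--Tate weights $0$ and $1$. It is therefore the Tate module of a $p$-divisible group over $\Z_p$ \cite{Bre00}. Since $p$ is odd, Raynaud's theorem \cite{Ray74} shows that the $n$-torsion of this group is an extension of $E_1[n]$ by $E_2[n]$ over $\Z_p$. Gluing it to the \'etale extension over $\Z[1/Np]$, we see that $c$ comes from an extension over $\Z[1/N]$.

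At $v\mid N$, we have $\dim\rH^1_f(\Q_v,V_p)=\dim\rH^0(\Q_v,V_p)=0$. So the localization of $c$ comes from $\rH^0(\Q_v,V_p/T_p)$.

Put $h_p=\prod_{v\mid N}\#\rH^0(\Q_v,V_p/T_p)$. We have shown that $h_pc\in\Sel_N(n)$. By Theorem \ref{th:uniform}, the integer $eh_p$ annihilates $\rH^1_f(\Q,V_p/T_p)$. This group is cofinitely generated over $\Z_p$, so it is finite. It is zero when $p\nmid eh_p$, and by Lemma \ref{le:bad} this is the case for all but finitely many $p$. This proves (1).

Each primary part of $\Sha(\sfM(1))$ is finite, and almost all of them are zero by (1). So $\Sha(\sfM(1))$ is finite. Since $\Hom(T_p,\Z_p(1))\simeq T_p(1)$, Flach's generalized Cassels--Tate pairing \cite{Fla90} puts the odd primary parts of $\Sha(\sfM(1))$ and $\Sha(\sfM(2))$ in perfect duality. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:h2}]
Let $n$ run through the powers of $p$. The Cartier dual of $E_1[n]\otimes E_2[n]$ is $M_n$. By Poitou--Tate duality, the kernel in question is dual to the direct limit of the groups of classes in $\rH^1(\Z[1/Np],M_n)$ that are trivial at all $v\mid Np\infty$. Such classes lie in $\Sel_N(n)$. So the kernel is a finitely generated $\Z_p$-module annihilated by $e$. It is finite, and it is zero when $p\nmid e$.
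\end{proof}

\end{document}
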